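\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent Proof. \quad}
\newcommand{\epf}{\hfill$\square$\medskip}
\newcommand{\Ex}{\mathbb E}

\begin{document}

\noindent
{\bf Increasing subsequences and the hard-to-soft edge transition to all orders, for every $\beta>0$}

\begin{quote}\small
As the Laguerre parameter $a$ grows, the hard edge gap probabilities of a $\beta$-ensemble tend to the soft edge ones. For every $\beta>0$ we prove a complete and uniform expansion of this transition in powers of $a^{-2/3}$. Each term is a differential operator with polynomial coefficients applied to the limit law, and the same operators serve for every eigenvalue. For $\beta=1,4$ this establishes the linear form hypothesis of Bornemann. We deduce complete expansions for the longest monotone subsequences of random permutations and involutions of fixed size, including the mean and variance in Ulam's problem. These had been derived only under unproved hypotheses.
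\end{quote}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Choose a permutation of $\{1,\dots,n\}$ uniformly at random, and write $L_n$ for the number of terms in its longest increasing subsequence. Baik, Deift and Johansson \cite{BDJ} proved that $(L_n-2\sqrt n)/n^{1/6}$ converges to the Tracy--Widom law $F_2$. Baik and Rains \cite{BR} found the laws $F_1$ and $F_4$ in the analogous problems for involutions. Borodin and Forrester \cite{BF} traced the Poissonized theorems for permutations and fixed point free involutions to a single property of the Laguerre ensemble
\begin{equation}\label{lag}
\frac1C\prod_{j=1}^N\lambda_j^{\beta(a+1)/2-1}e^{-\beta\lambda_j/2}\prod_{j<k}|\lambda_k-\lambda_j|^\beta,\qquad \lambda_j>0 .
\end{equation}
For all $\beta>0$ and $a>-1$ the smallest of the points $N\lambda_j$ have a joint limit as $N\to\infty$ \cite{RR}. Let $E_\beta(r;\lambda;a)$ be the probability that at most $r$ of the limit points lie below $\lambda$. Let $F_\beta(r;t)$ be the probability that at most $r$ eigenvalues of the stochastic Airy operator $-d^2/dx^2+x+2\beta^{-1/2}b'(x)$ of \cite{RRV} lie below $-t$. Thus $F_\beta(t):=F_\beta(0;t)$ is the Tracy--Widom law; the function called $F_4(t)$ in \cite{BF,Bo2} is our $F_4(2^{-2/3}t)$. The property in question is the hard-to-soft edge transition
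\begin{equation}\label{lim}
\lim_{a\to\infty}E_\beta\big(r;h^{-3}(1-ht);a\big)=F_\beta(r;t),\qquad h:=(2/a)^{2/3}.
\end{equation}
For $r=0$ and $\beta=1,2,4$ this is Theorem 1 and Corollary 2 of \cite{BF}. Ram\'{\i}rez and Rider \cite{RR,RR2} extended it to all $\beta$ and $r$, and Dumaz, Li and Valk\'o \cite{DLV} lifted it to the underlying operators.

Corrections to (\ref{lim}) have been obtained for $\beta=1,2,4$, where determinants are available. The first correction was studied by Baik and Jenkins \cite{BJ} and by Forrester and Mays \cite{FM}. Expansions to all orders are due to Bornemann \cite{Bo1,Bo2} and Yao and Zhang \cite{YZ}. Bornemann observed that the terms appear to be combinations of derivatives of $F_\beta$ with rational polynomial coefficients. For $\beta=2$ he verified this to order ten, and the structure is studied further in the recent preprint \cite{TWC}. For $\beta=1,4$ it is proved in \cite{Bo2} at first order, and assumed beyond that under the name {\it linear form hypothesis}; see also \cite{Bo3}. We know of no proved correction term for any other $\beta$.

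Our main result, Theorem \ref{t1}, is that for every $\beta>0$ and all $r,m\ge0$,
\begin{equation}\label{main}
E_\beta\big(r;h^{-3}(1-ht);a\big)=F_\beta(r;t)+\sum_{j=1}^mh^j\,T_jF_\beta(r;t)+O(h^{m+1})
\end{equation}
uniformly in $t\in\mathbb R$. Here $T_j$ is a differential operator in $t$ of order at most $2j$. It has polynomial coefficients and does not depend on $r$. With $\kappa:=2/\beta$,
\begin{equation}\label{T12}
T_1=\frac25t^2\partial_t-\frac\kappa{10}\partial_t^2,\qquad
T_2=\frac12T_1^2+\frac3{35}t^3\partial_t+\frac{2\kappa}{35}t\,\partial_t^2+\frac{1+4\kappa+\kappa^2}{140}\partial_t .
\end{equation}
We claim no novelty for the form of (\ref{main}) at $\beta=2$, and we do not treat joint laws of several eigenvalues.

A second obstacle appears in passing from Poissonized to fixed $n$. Johansson's de-Poissonization lemma \cite{Jo} leaves an error $O(n^{-1/6}\sqrt{\log n})$, which hides all corrections. The expansions for fixed $n$ in \cite{Bo1,Bo2} therefore use the analytic method of Jacquet and Szpankowski \cite{JS}. They rest on a {\it tameness hypothesis} about complex zeros of the generating functions, and on a further hypothesis about tails in the case of moments. For general involutions they are formal. Theorem \ref{t2} proves such expansions with no hypothesis. For example, with $M_k=\int t^k\,dF_2(t)$,
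\begin{align}
\Ex L_n&=2\sqrt n+M_1n^{1/6}+\frac12+\frac{M_2}{60}n^{-1/6}+O(n^{-1/2}),\label{mean}\\
{\rm Var}\,L_n&=(M_2-M_1^2)n^{1/3}+\frac{M_3-M_1M_2}{30}-\frac{67}{60}+O(n^{-1/3}).\label{var}
\end{align}
We do not prove the tameness hypothesis; our argument does not need it.

Section 2 recalls the diffusions which describe the two edges and proves the estimates we need for them. In Section 3 the Virasoro algebra is used to intertwine their generators to all orders. Section 4 turns this formal identity into (\ref{main}), and Section 5 treats increasing subsequences.

\section{The gap probabilities as hitting probabilities of diffusions}

Throughout, $\sigma=\sqrt{2\kappa}$, $\epsilon=h^{1/2}$, and $b$ is a standard Brownian motion. We fix $\beta$ and $r$, and constants may depend on them. By {\it interpolation} we mean the inequality $\|f\|_{C^j}\le C\|f\|_{C^0}^{1/2}\|f\|_{C^{2j}}^{1/2}$ on an interval, half line or rectangle of fixed size.

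Two known descriptions are our starting point. In each, the process starts at $+\infty$, and is restarted there whenever it explodes to $-\infty$. By \cite[Theorem 1.2]{RRV}, $F_\beta(r;t)$ is the probability that the solution of
\begin{equation}\label{soft}
dw=\sigma\,db+(x-w^2)\,dx,
\end{equation}
started at time $x=t$, explodes at most $r$ times. By \cite[Theorem 2 and erratum]{RR}, $E_\beta(r;\lambda;a)$ is the probability that the solution of
\begin{equation}\label{hard}
dp=\sigma p\,db+\big((a+\kappa)p-p^2-\lambda e^{-x'}\big)\,dx',
\end{equation}
started at time $x'=0$, has at most $r$ zeros. Zeros are crossed only downwards, and for $a>0$ each is followed by an explosion.

In (\ref{hard}) introduce a new time $x$ and coordinates $(t,w)$ by
$$
\lambda e^{-x'}=h^{-3}e^{-hx}=h^{-3}(1-ht),\qquad p=\epsilon^{-3}(1-ht)(1+\epsilon w).
$$
The initial value of $t$ is then the variable $t$ of (\ref{main}). By It\^o's formula the generator of $(t,w)$ in the time $x$ is
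\begin{equation}\label{Le}
L_\epsilon=(1-ht)\partial_t+\kappa(\rho\partial_w)^2+(t\rho^2-w^2+\epsilon\rho)\partial_w,\qquad \rho:=1+\epsilon w .
\end{equation}
At $\epsilon=0$ this is the generator of (\ref{soft}), with $t=x$. While $p>0$ we also write $\rho=e^{hx/2+\epsilon y}$, which gives
\begin{equation}\label{ysde}
dy=\sigma\,db+\Big(\frac2h\big(1-e^{-hx/2}\cosh\epsilon y\big)+\frac\epsilon2\Big)dx .
\end{equation}
A zero of $p$ corresponds to $y=-\infty$. For $h=0$ we read (\ref{ysde}) as (\ref{soft}), with $y=w$.

Put $w=\cot\theta$. Then
\begin{equation}\label{vf}
\partial_w=-\sin^2\theta\,\partial_\theta,\qquad w\partial_w=-\sin\theta\cos\theta\,\partial_\theta,\qquad w^2\partial_w=-\cos^2\theta\,\partial_\theta .
\end{equation}
So each process lifts to a continuous diffusion $\Theta$ on $\mathbb R$ with smooth $\pi$-periodic coefficients, and explosions become upward passages through $\pi\mathbb Z$. For the soft edge process started from $\theta$ at time $t$, define
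$$
u(t,\theta)=\Pr\big(\Theta_x<(r+1)\pi\ \hbox{ for all }x\ge t\big),\qquad\hbox{so that}\quad u(t,0)=F_\beta(r;t).
$$
The equation $L_0u=0$ goes back to Bloemendal and Vir\'ag \cite{BV}. We need it together with bounds on all derivatives, including at the degenerate points $\theta\in\pi\mathbb Z$.

\begin{prop}\label{p1}
The function $u$ is smooth on $\mathbb R^2$ and satisfies $L_0u=0$. Each of its partial derivatives is $O((1+|t|)^C)$ for some $C$, uniformly in $\theta$.
\end{prop}

\pf
We integrate by parts in one Gaussian variable, as in the Malliavin calculus. Let $\tau=1/(1+|t|)$. On $0\le s\le\tau$ write $b(t+s)-b(t)$ as a Brownian bridge plus $\xi s/\sqrt\tau$, with $\xi$ an independent standard Gaussian. Set
$$
V(s)=ts+s^2/2+\sigma\big(b(t+s)-b(t)\big),\qquad K=1+\sup_{s\le\tau}|V(s)| .
$$
Then $K$ has Gaussian tails, uniformly in $t$. Solve
$$
\psi'=V\psi+\eta,\qquad \eta'=-V^2\psi-V\eta,\qquad (\psi,\eta)(0)=(\sin\theta,\cos\theta).
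$$
The ratio $\psi'/\psi$ solves (\ref{soft}), so $(\psi,\psi')(\tau)=R(\sin\Theta,\cos\Theta)$ with $\Theta=\Theta_{t+\tau}$ and $R>0$. A change in $\xi$ adds a constant to the potential $V'$. The usual Wronskian identities therefore give
$$
\partial_\theta\Theta=R^{-2},\qquad \partial_\xi\Theta=-\sigma\tau^{-1/2}IR^{-2},\qquad I:=\int_0^\tau\psi^2ds .
$$
With $J=\sqrt\tau/(\sigma I)$ we have $\partial_\theta\Theta=-J\partial_\xi\Theta$. Hence, for smooth $f$ and weights $H$,
\begin{equation}\label{ibp}
\partial_\theta\Ex[f(\Theta)H]=\Ex\big[f(\Theta)\big(\partial_\theta H+\partial_\xi(JH)-\xi JH\big)\big].
\end{equation}

Gronwall's inequality for $(\psi,\eta/K)$ bounds $K,|\psi|,|\eta|,|\psi'|,|\eta'|$ by $Q:=e^{CK}$. It does so also after complex shifts of $\theta$ and $\xi$ of modulus at most 1. By Cauchy's estimate each derivative of $I$ in $(\theta,\xi)$ is thus $O(Q^2)$. For a lower bound let $\|\psi\|=\sup_{s\le\tau}|\psi|$. The equation for $\psi$ gives
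$$
2\|\psi\|\ge s|\cos\theta|-Qs^2-K\|\psi\|s,\qquad 0\le s\le\tau .
$$
Take $s=\tau/(4Q)$ if $|\cos\theta|\ge1/2$, and use $\|\psi\|\ge|\sin\theta|$ otherwise. In both cases $\|\psi\|\ge\tau/(36Q)$. Since $|\psi'|\le Q$, it follows that $I\ge c\tau^3Q^{-4}$.

All moments of $Q$ are bounded uniformly in $t$, so iterating (\ref{ibp}) from $H=1$ gives $|\partial_\theta^j\Ex f(\Theta)|\le C_j\tau^{-C_j}\sup|f|$. These bounds survive bounded pointwise limits of $f$, and so hold for bounded Borel $f$. The choice $f=u(t+\tau,\cdot)$ bounds the $\theta$-derivatives of $u$.

For $t<t'$, It\^o's formula applied to $u(t',\cdot)$ now writes $u(t,\theta)-u(t',\theta)$ as the expected integral over $[t,t']$ of the spatial part of $L_0$ acting on $u(t',\cdot)$. Hence $u$ is locally Lipschitz in $t$, and by interpolation its $\theta$-derivatives are jointly continuous. Dividing by $t'-t$ gives $L_0u=0$. This equation expresses all $t$-derivatives through $\theta$-derivatives.
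\epf

The next lemma shows that at late times the count of zeros is settled quickly.

\begin{lemma}\label{l1}
Let $X\ge2$, and start (\ref{ysde}) at time $X$.

{\rm (a)} If $0\le h\le1$ and $y(X)\in[0,\infty]$, then $y$ ever reaches $-\infty$ with probability $O(e^{-c\sqrt X})$.

{\rm (b)} If $0<2hX\le1$, then $y$ stays in $(-\infty,0)$ throughout $[X,2X]$ with probability $O(e^{-cX})$.

\noindent The constants do not depend on $h$ or $y(X)$.
\end{lemma}

\pf
(a) For $|y|\le\sqrt x/2$ we have $\cosh\epsilon y\le e^{hx/8}$. The drift is then at least $\frac2h(1-e^{-3hx/8})\ge1$, and it is also at least 1 when $h=0$. Suppose $y$ first meets the curve $-\sqrt x/2$ at $x_2$, and let $x_1$ be its last earlier zero. Then
$$
\sigma\big(b(x_2)-b(x_1)\big)\le-(x_2-x_1)-\sqrt{x_2}/2 .
$$
A union bound over the integer parts of $x_2$ and $x_2-x_1$ bounds the probability of this by $C\sum_{j\ge X-1}\sum_{i\ge0}e^{-c(i+\sqrt j)^2/(i+1)}$, which gives (a).

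(b) On a unit time interval, condition on the starting point and on the bridge of $b$. Suppose that two values $\xi_1<\xi_2$ of the increment of $b$ both give solutions $y_1\le y_2$ staying in $(-\infty,0)$. Their difference $D=y_2-y_1$ starts at 0 and satisfies
$$
D'\ge\sigma(\xi_2-\xi_1)+\tfrac12(y_1^2-y_2^2)\ge\sigma(\xi_2-\xi_1)+\tfrac12D^2 .
$$
As $D$ does not blow up in unit time, $\sigma(\xi_2-\xi_1)\le\pi^2/2$. The increment is thus confined to an interval of fixed length, and the probability of staying is at most a constant less than 1. Now iterate with the Markov property.
\epf

Write $g(k)=1$ for $k\le r$, and $g(k)=0$ otherwise.

\begin{cor}\label{c1}
As $t\to+\infty$, the function $u-g(k)$ and each of its derivatives decay faster than every power of $t$, uniformly for $k\in\mathbb Z$ and $k\pi\le\theta\le k\pi+\pi/2$. Moreover $\partial_tF_\beta(r;t)$ is a Schwartz function, and $F_\beta(r;t)$ decays rapidly as $t\to-\infty$.
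\end{cor}

\pf
The first statement follows from Lemma \ref{l1}(a) with $h=0$, Proposition \ref{p1} and interpolation. Next apply the min-max principle with $r+1$ fixed smooth test functions of disjoint supports. It bounds the $(r+1)$-th eigenvalue of the stochastic Airy operator above by a maximum of $r+1$ Gaussian variables. So $F_\beta(r;t)=O(e^{-ct^2})$ as $t\to-\infty$, and interpolation applies again.
\epf

\section{The Virasoro algebra and an intertwining of the generators}

Let $\mathcal W$ be the algebra of differential operators in $(t,w)$ with polynomial coefficients. Let $\mathcal A$ be the subalgebra generated by $t$, $\partial_t$ and the three vector fields (\ref{vf}). Its elements act on smooth functions of $(t,\theta)$. Let $\mathcal D_j$ be the span over $\mathbb Q[\kappa,\kappa^{-1}]$ of the operators
$$
t^i\partial_t^k,\qquad i,k\ge0,\quad i+2k\in\{4j,4j-3,4j-6,\dots\}.
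$$
Note that $\mathcal D_i\mathcal D_j\subset\mathcal D_{i+j}$. The aim of this section is the following.

\begin{prop}\label{p2}
There are operators $A_j\in\mathcal A$ and $T_j\in\mathcal D_j$, equal to $1$ for $j=0$ and annihilating constants for $j\ge1$, such that $A=\sum_j\epsilon^jA_j$ has these properties.

{\rm (i)} Every coefficient of the formal series $L_\epsilon A$ lies in the left ideal $\mathcal WL_0$.

{\rm (ii)} For smooth $\phi(t,\theta)$ we have $(A\phi)(t,0)=\sum_jh^jT_j[\phi(t,0)]$.

\noindent The operators $T_1$ and $T_2$ are given by (\ref{T12}).
\end{prop}

It is known that $L_0$ and $L_\epsilon$ are quantum Painlev\'e operators, related to the null vector equation of Belavin, Polyakov and Zamolodchikov \cite{BPZ}; see Rumanov \cite{Ru}. Lemma \ref{l2} below is the covariance of that equation, in a gauge suited to the boundary $\theta=0$. Lemma \ref{l3} is in the spirit of the formal constructions of irregular vectors in \cite{GT,IILZ,Na}. We prove both directly.

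The Virasoro algebra has generators $\ell_v$, linear in the Laurent polynomial $v(\omega)$, with
$$
[\ell_f,\ell_v]=\ell_{fv'-f'v}+\frac{\sf c}{12}{\rm Res}(fv'''),\qquad {\sf c}:=13-6\kappa-6/\kappa .
$$
Write $e_j=\ell_{\omega^j}$. Let $W$ be the module induced from a vector $\Omega$ with $e_{-2}\Omega=\kappa^{-1}\Omega$ and $e_j\Omega=0$ for all other $j<0$. By the Poincar\'e--Birkhoff--Witt theorem, $W$ is freely generated by $\Omega$ over the enveloping algebra of the $e_j$, $j\ge0$. Each vector is annihilated by $e_{-k}$ for large $k$.

In $\mathcal W$ put
$$
\zeta=\kappa\partial_w,\qquad z=t+\zeta,\qquad B=\partial_t-w^2\partial_w,\qquad\hbox{so that}\quad L_0=B+\kappa^{-1}\zeta z .
$$
With $\gamma=1/(2\kappa)$, define for polynomials $v$
\begin{equation}\label{Lv}
\mathcal L_v=v(t)\partial_t-\frac w\kappa\big(v(z)-v(t)\big)+(1-\gamma)\Big(\frac{v(z)-v(t)}{z-t}-\frac32v'(z)+\frac12v'(t)\Big).
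\end{equation}
Both $v(z)-v(t)$ and the last bracket are polynomials in $t,\zeta$ divisible by $\zeta$. Hence $\mathcal L_v\in\mathcal A$, and by (\ref{vf})
\begin{equation}\label{bdry}
\mathcal L_v1=0,\qquad(\mathcal L_v\phi)(t,0)=v(t)\partial_t\phi(t,0).
\end{equation}

\begin{lemma}\label{l2}
There is a linear map $\Phi:W\to\mathcal A$ with $\Phi(\Omega)=1$ and $\Phi(\ell_v\Psi)=\mathcal L_v\Phi(\Psi)$ for polynomials $v$. For every $\Psi\in W$,
$$
\mathcal E(\Psi):=B\,\Phi(\Psi)+\zeta\sum_{k\ge0}z^k\Phi(e_{-k-1}\Psi)\ \in\ \mathcal WL_0 .
$$
\end{lemma}

\pf
The elements $D_t=\partial_t+w/\kappa$ and $D_z=-w/\kappa$ obey the commutation relations of the partial derivatives in independent variables $(t,z)$. We may therefore compute with differential operators on the half plane $z>t$, where $\zeta=z-t$ and $B=D_t+D_z-\kappa D_z^2\zeta$. Put
$$
P_v=v(t)D_t+\tfrac12(1-\gamma)v'(t),\qquad C_v=v(z)D_z+\Delta v'(z),\qquad \Delta=\tfrac12(3\gamma-1).
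$$
Then $\mathcal L_v=\zeta^{\gamma-1}(P_v+C_v)\zeta^{1-\gamma}$. Each of $v\mapsto P_v$ and $v\mapsto C_v$ respects the bracket $fv'-f'v$, and they commute with one another. Thus $\Phi$ is well defined.

Let $f(\omega)=1/(\omega-z)=\sum_kz^k\omega^{-k-1}$ and $\chi(\Psi)=\zeta^{1-\gamma}\Phi(\Psi)$. Since $2\kappa\gamma=1$,
$$
\zeta^{-\gamma}B\zeta^{\gamma-1}=-\kappa D_z^2+\zeta^{-1}D_t+\tfrac12(1-\gamma)\zeta^{-2}=-\kappa D_z^2-P_f .
$$
Therefore
\begin{equation}\label{three}
\zeta^{-\gamma}\mathcal E(\Psi)=-\kappa D_z^2\chi(\Psi)-P_f\chi(\Psi)+\chi(\ell_f\Psi),
\end{equation}
where powers of $z$ in the last term stand on the left. For a polynomial $v$, Taylor expansion at $\omega=z$ gives
$$
fv'-f'v=v(z)\partial_zf+2v'(z)f+\varphi,\qquad
\varphi=\tfrac32v''(z)+\tfrac23v'''(z)(\omega-z)+\cdots,
$$
with $\varphi$ a polynomial in $\omega$ and $z$. Write $S=P_v+C_v$ and $\tilde S=S+2v'(z)$. Replacing $\Psi$ by $\ell_v\Psi$ changes the three terms of (\ref{three}) according to
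\begin{align*}
D_z^2S&=\tilde SD_z^2+(1+2\Delta)v''(z)D_z+\Delta v'''(z),\\
P_fS&=\tilde SP_f+P_\varphi,\\
\chi(\ell_f\ell_v\Psi)&=\tilde S\chi(\ell_f\Psi)+\Big(P_\varphi+\tfrac32v''(z)D_z+\big(\tfrac23\Delta+\tfrac{\sf c}{12}\big)v'''(z)\Big)\chi(\Psi).
\end{align*}
In the last two lines the term $v(z)\partial_zf$ has cancelled against the commutator of $v(z)D_z$ with the $z$-dependence of $f$. Now $\kappa(1+2\Delta)=\frac32$ and $(\kappa-\frac23)\Delta=\frac{\sf c}{12}$, so all the extra terms cancel in (\ref{three}). Thus
$$
\mathcal E(\ell_v\Psi)=\zeta^\gamma\tilde S\zeta^{-\gamma}\,\mathcal E(\Psi),\qquad
\zeta^\gamma\tilde S\zeta^{-\gamma}=\tilde S-\gamma\frac{v(z)-v(t)}{z-t}\in\mathcal W .
$$
As $\mathcal E(\Omega)=L_0$, the lemma follows.
\epf

We next construct a vector $\Psi$ for which $\mathcal E(\Psi)$ involves the hard edge generator. Put $\delta=(1-\kappa)/2$ and
$$
Y_k=e_{-k-1}-h^{k+1}e_0-\kappa^{-1}\big(kh^{k-1}-\delta^2(k+1)h^{k+2}\big),\qquad k\ge0 .
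$$
Direct computation gives
\begin{equation}\label{YY}
[Y_j,Y_k]=(j-k)Y_{j+k+2}+(k+1)h^{j+1}Y_{k+1}-(j+1)h^{k+1}Y_{j+1}.
\end{equation}
Give $e_j$ the degree $j+2$. Let $W_d$ be the span of the ordered monomials in $e_0,e_1,\dots$ of degrees $d,d-3,d-6,\dots$, applied to $\Omega$. Write $\langle\Psi\rangle$ for the coefficient of $\Omega$ in $\Psi$.

\begin{lemma}\label{l3}
There is a unique series $\Psi=\sum_jh^j\Psi_j$, $\Psi_j\in W$, with $\langle\Psi\rangle=1$ and $Y_k\Psi=0$ for all $k\ge0$. It has $\Psi_0=\Omega$ and $\Psi_j\in W_{4j}$, with coefficients in $\mathbb Q[\kappa,\kappa^{-1}]$.
\end{lemma}

\pf
Write $Y_k=\sum_ih^iY_k^{(i)}$. Commutators lower the degree by 3, and central terms lower it by 6. By induction on the length of a monomial, $Y_k^{(0)}$ therefore maps $W_d$ into $W_{d-k-2}$. If top degree parts are regarded as polynomials in commuting variables $x_j$ standing for the $e_j$, it acts on them as the derivation
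\begin{equation}\label{der}
\frac{2k+1}\kappa\frac\partial{\partial x_k}+\sum_{j\ge k+2}(j+k+1)\,x_{j-k-2}\frac\partial{\partial x_j}.
\end{equation}
Inspection of the remaining terms shows that $Y_k^{(i)}W_d\subset W_{d-k-2+4i}$ for all $i$.

For $I=(k_1\ge\dots\ge k_s\ge0)$ put $|I|=\sum_i(k_i+2)$ and $Y_I=Y_{k_s}\cdots Y_{k_1}=\sum_ih^iY_I^{(i)}$. The empty sequence is allowed. We claim that no nonzero $\Xi\in W$ has $\langle Y_I^{(0)}\Xi\rangle=0$ for all $I$. Indeed, let $x_k$ be the variable of largest index in the top degree part of $\Xi$. On that part only the first term of (\ref{der}) acts, and the result is nonzero and involves no larger index. Repeating this step we reach a nonzero constant.

Consequently the linear map
$$
\Xi\mapsto\big(\langle Y_I^{(0)}\Xi\rangle\big)_{|I|\in\{d,d-3,\dots\}}
$$
is injective on $W_d$, the other $I$ giving zero. The dimensions agree, so it is bijective. This holds for every complex $\kappa\ne0$, so its determinant is a unit of $\mathbb Q[\kappa,\kappa^{-1}]$.

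Now consider the equations $\langle Y_I\Psi\rangle=\delta_{I,\emptyset}$. At order $h^0$ they give $\Psi_0=\Omega$. At order $h^j$, $j\ge1$, they read
$$
\langle Y_I^{(0)}\Psi_j\rangle=-\sum_{i=1}^j\langle Y_I^{(i)}\Psi_{j-i}\rangle .
$$
By induction the right side vanishes unless $|I|\in\{4j,4j-3,\dots\}$. So there is a unique solution $\Psi_j$, and it lies in $W_{4j}$.

By (\ref{YY}), each product $Y_IY_k$ can be reordered into a combination of $Y_{I'}$, $I'\ne\emptyset$, with coefficients polynomial in $h$. Hence $\langle Y_IY_k\Psi\rangle=0$ for all $I$. If $Y_k\Psi$ were nonzero, its lowest coefficient in $h$ would contradict the claim.
\epf

\noindent Proof of Proposition \ref{p2}. \quad
Let $Z=1-hz$. Summing $z^kY_k\Psi=0$ over $k$, and using $\mathcal L_1=\partial_t$, gives
\begin{equation}\label{EPsi}
Z\,\mathcal E(\Psi)=\Big((1-ht)\partial_t+\Big[-Zw^2+\frac{z-\delta^2h^2}Z\Big]\partial_w\Big)\Phi(\Psi).
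\end{equation}
On the other hand (\ref{Le}) can be rewritten as
$$
L_\epsilon=(1-ht)\partial_t+\big[-w^2Z+w\big(2\epsilon z+(1+\kappa)h\big)+z+(1+\kappa)\epsilon\big]\partial_w .
$$
We conjugate by the formal series
$$
G=\exp\Big(\frac1\kappa\int_t^z\mu(s)\,ds\Big)\in\mathcal A[[\epsilon]],\qquad \mu(s)=-\frac{\epsilon s+\delta h}{1-hs}.
$$
Write $\mu$ for $\mu(z)$. Then
$$
G^{-1}wG=w-\mu,\qquad G^{-1}(1-ht)\partial_tG=(1-ht)\partial_t+Z\mu'\partial_w .
$$
We also have the identities
$$
(w-\mu)^2=w^2-2w\mu-\kappa\mu'+\mu^2,\qquad 2\epsilon z+(1+\kappa)h=2\kappa h-2Z\mu,\qquad Z\mu'=h\mu-\epsilon .
$$
They show that the square bracket for $G^{-1}L_\epsilon G$ is
$$
-w^2Z+2\kappa hw+z+Z\mu^2+2\delta h\mu=-Zw^2+\frac{z-\delta^2h^2}Z .
$$
Comparison with (\ref{EPsi}) gives $L_\epsilon G\Phi(\Psi)=GZ\,\mathcal E(\Psi)$. Thus $A=G\Phi(\Psi)$ satisfies (i), by Lemma \ref{l2}.

The series $G-1$ is divisible by $\zeta$, so $G$ fixes constants and does not change values at $\theta=0$. By (\ref{bdry}), (ii) holds with $T_j$ obtained from $\Psi_j$ by the substitution $e_i\mapsto t^i\partial_t$. Since $\Psi_j\in W_{4j}$ we have $T_j\in\mathcal D_j$. Since $\langle\Psi\rangle=1$, the $A_j$ and $T_j$ with $j\ge1$ annihilate constants.

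Finally, the equations of Lemma \ref{l3} at the first two orders are
\begin{align*}
(e_{-1},\ e_{-2}-\kappa^{-1},\ e_{-3},\ e_{-4})\Psi_1&=(e_0\Omega,\ 0,\ 2\Omega/\kappa,\ 0),\\
(e_{-1},\ e_{-2}-\kappa^{-1},\ e_{-3},\ e_{-4})\Psi_2&=(e_0\Psi_1-\delta^2\Omega/\kappa,\ e_0\Omega,\ 2\Psi_1/\kappa,\ 3\Omega/\kappa),
\end{align*}
with $e_{-k}$ giving zero for $k\ge5$. With $P=\frac25e_2-\frac\kappa{10}e_0^2$, their solution is
$$
\Psi_1=P\Omega,\qquad\Psi_2=\Big(\frac12P^2+\frac3{35}e_3+\frac{2\kappa}{35}e_1e_0+\frac{1+4\kappa+\kappa^2}{140}e_0\Big)\Omega .
$$
This gives (\ref{T12}).
\epf

\section{The hard-to-soft edge transition to all orders}

We can now state the main theorem.

\begin{thm}\label{t1}
Let $\beta>0$, let $r,m\ge0$ be integers, and let $T_j\in\mathcal D_j$ be the operators of Proposition \ref{p2}. As $a\to\infty$, with $h=(2/a)^{2/3}$,
$$
\sup_{t\in\mathbb R}\Big|E_\beta\big(r;h^{-3}(1-ht);a\big)-\sum_{j=0}^mh^jT_jF_\beta(r;t)\Big|=O(h^{m+1}).
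$$
The expansion may be differentiated in $t$ any number of times, with the same order of error, uniformly for $t\le1/(2h)$.
\end{thm}

Two consequences can be read off at once.

\begin{cor}\label{c2}
For every $\beta>0$ and $r\ge0$, the supremum over $t$ of the error in (\ref{lim}) is of exact order $a^{-2/3}$. The linear form hypothesis of \cite{Bo2} holds at every order.
\end{cor}

\pf
If $T_1F_\beta(r;\cdot)$ vanished identically, the density would be a multiple of $e^{4t^3/(3\kappa)}$, which is absurd. The scaling in \cite{Bo2} differs from ours by $t\mapsto t-ht^2/4$. Since $t^2\partial_t\in\mathcal D_1$, Taylor expansion preserves the form $\sum_jh^j\mathcal D_j$. For $\beta=4$ there is a further rescaling by $2^{2/3}$, which multiplies $h^jt^i\partial_t^k$ by $2^{2(j-i+k)/3}$. This factor is rational because $i+2k\equiv j$ modulo 3.
\epf

\noindent Proof of Theorem \ref{t1}. \quad
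Let $M=2m+2$ and $U=\sum_{j\le M}\epsilon^jA_ju$. By Propositions \ref{p1} and \ref{p2}, the formal series $L_\epsilon Au$ vanishes for $\theta\notin\pi\mathbb Z$, and so everywhere by continuity. As $L_\epsilon$ is a polynomial in $\epsilon$ with coefficients in $\mathcal A$,
\begin{equation}\label{res}
L_\epsilon U=O\big(\epsilon^{M+1}(1+|t|)^C\big)
\end{equation}
uniformly in $\theta$. Here and below $C$ depends on $M$. Put $X=\epsilon^{-\nu}$, where $\nu\in(0,\frac12)$ will be fixed at the end, and suppose first that $|t|\le X/2$.

Run the hard edge process from $(t,0)$. For $|x|\le2X$ we have $t(x)=x+O(hX^2)$, so the starting time lies in $(-X,X)$. Let $S$ be the first time $x\ge X$ at which $p\le0$ or $y\in[0,\infty]$, or $2X$ if that is smaller. It\^o's formula and (\ref{res}) give
\begin{equation}\label{ito}
U(t,0)=\Ex\,U\big(t(S),\Theta_S\big)+O(\epsilon^{M+1}X^C).
\end{equation}
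By Lemma \ref{l1}(b) the event $S=2X$ has probability $O(e^{-cX})$, and on it $U=O(X^C)$.

Suppose that $S<2X$. At time $S$ we have either $w\le-1/\epsilon$ or $w\in[0,\infty]$. Hence
$$
k\pi-\arctan\epsilon\le\Theta_S\le k\pi+\pi/2,
$$
where $k$ is the number of zeros of $p$ up to and including time $S$. A further zero requires $y$ to travel from $[0,\infty]$ to $-\infty$ after time $X$. By Lemma \ref{l1}(a) and the strong Markov property this has probability $O(e^{-c\sqrt X})$. Thus
\begin{equation}\label{count}
E_\beta\big(r;h^{-3}(1-ht);a\big)=\Ex[g(k);S<2X]+O(e^{-c\sqrt X}).
\end{equation}

It remains to compare $U$ with $g(k)$ at time $S$. The $A_j$ with $j\ge1$ annihilate constants. So by Corollary \ref{c1}, $U-g(k)$ and its derivatives are smaller than every power of $1/X$ on $[k\pi,k\pi+\pi/2]$. On $[k\pi-\epsilon,k\pi]$ use Taylor's formula of order $M$ at $k\pi$. By Proposition \ref{p1} its remainder is $O(\epsilon^{M+1}X^C)$.

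None of the exponents $C$ depends on $\nu$, so we may choose $\nu$ with $\nu C\le1$. Then (\ref{ito}), (\ref{count}) and Proposition \ref{p2}(ii) give
$$
E_\beta\big(r;h^{-3}(1-ht);a\big)=\sum_{j=0}^{m+1}h^jT_jF_\beta(r;t)+O(\epsilon^M).
$$
For $j\ge1$ the functions $T_jF_\beta$ are of Schwartz class, by Corollary \ref{c1}. The last term of the sum can therefore be absorbed in the error, which proves the estimate for $|t|\le X/2$. At $t=\pm X/2$ it shows that the left side is within $O(h^{m+1})$ of 1 and of 0 respectively. The left side is monotone in $t$, and the expansion is within $O(h^{m+1})$ of the same values for $|t|\ge X/2$. So the estimate holds for all $t$.

To differentiate, we first bound $E_\beta$ for complex $\lambda$. Take $a$ so large that the exponent $\alpha=\beta(a+1)/2-1$ is nonnegative. In (\ref{lag}), write the probability that exactly $k$ of the $N\lambda_j$ lie below $\lambda$ as an integral. Substitute $\lambda u_i$, $0<u_i<1$, for these $k$ points, and $\lambda+v_j$, $v_j>0$, for the others. The integrand then depends on $\lambda$ only through nonnegative powers of $\lambda$, $\lambda+v_j$ and $v_j+\lambda(1-u_i)$, and through the factor
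$$
\exp\Big(-\frac{\beta\lambda}{2N}\Big(N-k+\sum_iu_i\Big)\Big).
$$
For ${\rm Re}\,\lambda>0$ it is analytic, with modulus at most $e^{\beta(|\lambda|-{\rm Re}\,\lambda)/2}$ times its value at $|\lambda|$. Summing over $k\le r$ and using Montel's theorem, we see that $E_\beta(r;\lambda;a)$ is analytic there, with
$$
|E_\beta(r;\lambda;a)|\le e^{\beta(|\lambda|-{\rm Re}\,\lambda)/2}.
$$
Cauchy's estimate on discs of radius $\sqrt\lambda$ gives $\partial_t^jE_\beta=O(h^{-j/2})$ for $t\le1/(2h)$. By interpolation, the $j$-th derivative of the remainder of order $m'$ is $O(h^{(m'+1-j)/2})$. Take $m'$ large and absorb the surplus terms.
\epf

\section{Increasing subsequences and de-Poissonization}

We treat four problems together. In each, $p(n;l)$ is the probability of the stated event for a uniformly chosen object. We write ``f.p.f.'' for fixed point free.
\begin{center}
\begin{tabular}{cllccc}
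&object&longest subsequence&$\beta$&$a$&$q$\\\hline
I&permutation of $n$&increasing, $\le l$&2&$l$&$2n$\\
II&f.p.f.\ involution of $2n$&decreasing, $\le2l$&1&$2l+1$&$2n$\\
III&f.p.f.\ involution of $2n$&increasing, $\le l$&4&$(l-1)/2$&$2n$\\
IV&involution of $n$&increasing, $\le l$&1&$l$&$n$
\end{tabular}
\end{center}

\begin{thm}\label{t2}
Let $n_*=\kappa q/2$ and $t=(a-2\sqrt{n_*})/n_*^{1/6}$. There are operators $D_j\in\mathcal D_j$, annihilating constants, such that in cases I--III and for every $m\ge0$,
$$
p(n;l)=F_\beta(t)+\sum_{j=1}^mn_*^{-j/3}D_jF_\beta(t)+O\big(n^{-(m+1)/3}\big)
$$
uniformly in $l\ge1$. The first of them is
$$
D_1=-\frac{t^2}{60}\partial_t-\frac{3\kappa}5\partial_t^2 .
$$
In case IV there is a complete uniform expansion in powers of $n^{-1/6}$. Its leading term is $F_1(t)$, and its other terms are combinations of derivatives of $F_1$ with polynomial coefficients.
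\end{thm}

Let $f_\infty(s)=\sum_jc_js^j$ be $e^{s^2/2}$ in cases I--III, and $e^{s+s^2/2}$ in case IV. Define $f(s)=\sum_nc_q\,p(n;l)s^q$, with $q$ depending on $n$ as in the table and $p(0;l)=1$. We use two known facts. First, by \cite{Ra,BR}, in the four cases $f(s)$ equals the Haar average
\begin{equation}\label{grp}
\big\langle e^{s{\rm Tr}(U+U^\dagger)/\sqrt2}\big\rangle_{U(l)},\quad
\big\langle e^{s{\rm Tr}\,U}\big\rangle_{USp(2l)},\quad
\big\langle e^{s{\rm Tr}\,U}\big\rangle_{O(l)},\quad
e^s\big\langle e^{s{\rm Tr}\,U}\big\rangle_{O^-(l+1)} .
\end{equation}
Second, by \cite[Section 2]{BF}, completed in \cite{FM} and \cite[Section 2]{Bo2}, for $s\ge0$ and $l\ge1$
\begin{equation}\label{pois}
\mathcal P(s):=f(s)/f_\infty(s)=E_\beta(0;\kappa s^2/2;a).
\end{equation}

The tameness hypothesis will be replaced by an elementary bound. The traces in (\ref{grp}) are real, so $|f(s)|\le f({\rm Re}\,s)$. For real $x$ we have $f(x)\le f_\infty(x)$ in cases I--III, because $f$ is even and $p\le1$. In case IV the average over $O^-(l+1)$ is at most twice the average over $O(l+1)$. So in all cases, for all complex $s$,
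\begin{equation}\label{key}
|f(s)|\le2f_\infty({\rm Re}\,s),\qquad|\mathcal P(s)|\le2e^{({\rm Im}\,s)^2/2}.
\end{equation}

Fix a large integer $M$, and let $K=12M$. Let $\tilde E(\lambda)$ be the expansion of Theorem \ref{t1} with $r=0$ and $m=3M$, regarded as a function of $\lambda$. Let $\Pi(s)$ be the Taylor polynomial of $\tilde E(\kappa s^2/2)$ in powers of $s^2-q$, with $K$ terms.

\begin{lemma}\label{l4}
Uniformly for $h^{-3}\asymp q$,
$$
p(n;l)=c_q^{-1}[s^q]\big(f_\infty\Pi\big)+O\big(q^{1/2-M/42}\big).
$$
\end{lemma}

\pf
Put $s_0=\sqrt q$ and $d=|s-s_0|$. The $k$-th derivative of $\tilde E$ is $O(h^{2k})=O(q^{-2k/3})$, so $\Pi(s)=O((1+d)^{2K})$ for all complex $s$. For real $s$ with $d\le q^{1/12}$, (\ref{pois}), Theorem \ref{t1} and Taylor's formula give $\mathcal P-\Pi=O(q^{-M})$.

Consider the entire function $(\mathcal P-\Pi)(s)\,e^{-(s-s_0)^2}$. It is $O(q^{-M})$ on the real line, and by (\ref{key}) it is $O(e^{2({\rm Im}\,s)^2})$ everywhere. The three lines theorem, applied between the heights $0$ and $2\,{\rm Im}\,s$, gives
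$$
|\mathcal P(s)-\Pi(s)|\le Cq^{-M/2}e^{4d^2}.
$$
On the right half of the circle $|s|=s_0$ we have $|f_\infty(s)|\le f_\infty({\rm Re}\,s)\le f_\infty(s_0)e^{-d^2/4}$. Using (\ref{key}) again, we obtain there
$$
|f-f_\infty\Pi|\le Cf_\infty(s_0)\min\big(q^{-M/2}e^{4d^2},\,e^{-d^2/5}\big)\le Cf_\infty(s_0)\,q^{-M/42}.
$$
The same bound holds on the left half. In cases I--III this is by evenness, and in case IV it is because $f_\infty({\rm Re}\,s)\le e^{-s_0}f_\infty(s_0)$ there. Laplace's method gives $c_q\asymp q^{-1/2}s_0^{-q}f_\infty(s_0)$, and Cauchy's estimate finishes the proof.
\epf

\noindent Proof of Theorem \ref{t2}. \quad
Suppose first that $|t|\le n_*^{1/12}$. Define $t_1$ by $n_*=h^{-3}(1-ht_1)$, and put $b_k=c_q^{-1}[s^q]\big((s^2-q)^kf_\infty\big)$. Lemma \ref{l4} states that, up to an arbitrarily small power of $n$,
\begin{equation}\label{jasz}
p(n;l)\approx\sum_{k<K}\frac{b_k}{k!}\Big(-\frac{\kappa h^2}2\Big)^k\sum_{j\le3M}h^j\big(\partial_t^kT_jF_\beta\big)(t_1).
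\end{equation}
In cases I--III, $\sum_kb_kv^k/k!=e^{-qv}(1+2v)^{q/2}$. So $b_k$ is a polynomial in $q$ of degree at most $k/2$, with $b_0=1$, $b_1=0$ and $b_2=-2q$. Substitute $q=2\kappa^{-1}h^{-3}(1-ht_1)$. We have $t\in\mathcal D_1$, and $\partial_t^k\in\mathcal D_{2k-3i}$ for $i\le k/2$. Hence (\ref{jasz}) has the form $\sum_jh^j\mathcal D_j$ applied to $F_\beta$, and its first order operator is $T_1-\frac\kappa2\partial_t^2$.

With $h_*=n_*^{-1/3}$, the two sets of variables are related by
$$
h=h_*(1+h_*t/2)^{-2/3},\qquad t_1=t\,(1+h_*t/4)(1+h_*t/2)^{-4/3}=t-\tfrac5{12}h_*t^2+\cdots .
$$
Since $h_*t^2\le n_*^{-1/6}$, Taylor expansion is valid to any order. It preserves the form of the series because $t^2\partial_t\in\mathcal D_1$. Surplus terms are bounded by Corollary \ref{c1}, and can be absorbed in the error. This gives the expansion, with $D_1=T_1-\frac\kappa2\partial_t^2-\frac5{12}t^2\partial_t$.

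In case IV, Laplace's method on the circle $|s|=\sqrt q$ gives $q^{-k/2}b_k$ a complete expansion in powers of $q^{-1/2}$. The $k$-th term of (\ref{jasz}) is then $O(n^{-k/6})$, and the same substitutions yield a series in $n^{-1/6}$.

For $|t|>n_*^{1/12}$ use the monotonicity of $p(n;l)$ in $l$ and Corollary \ref{c1}, as in the proof of Theorem \ref{t1}.
\epf

Since the error is uniform and of arbitrarily high order, it can be summed over $l$. We state the outcome for Ulam's problem.

\begin{cor}\label{c3}
With $D_0=1$, to all orders,
$$
\Ex L_n\sim2\sqrt n+\frac12+\sum_{j\ge0}n^{1/6-j/3}\int t\,d(D_jF_2)(t).
$$
Every moment of $L_n$ has a complete expansion, and in particular (\ref{mean}) and (\ref{var}) hold.
\end{cor}

\pf
Let $\tilde p(x)$ be the expansion of Theorem \ref{t2} in case I, with $l$ replaced by a real variable $x$. Then $\Pr(L_n=l)=\tilde p(l)-\tilde p(l-1)+O(n^{-(m+1)/3})$ for $1\le l\le n$, and the differences outside this range have negligible moments. The derivative $\tilde p'$ is a Schwartz function on the scale $n^{1/6}$. Poisson summation therefore replaces $\sum_ll^k(\tilde p(l)-\tilde p(l-1))$ by the corresponding integral, with an error below every power of $n$.

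So, to any order, the moments of $L_n$ are those of the convolution of $\tilde p'$ with the uniform law on $(0,1)$. Integration by parts gives $\int t\,d(D_1F_2)=M_2/60$ and $\int t^2\,d(D_1F_2)=M_3/30-6/5$. The uniform law adds $1/2$ to the mean and $1/12$ to the variance.
\epf

\end{document}
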